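\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\sub}{2^{O(\sqrt n\,\log^{3/2} n)}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Ascending Auctions and Parametric Assignment in Two Sided Matching Markets: A Subexponential Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how often the assignment can change as prices rise in a two sided matching market with non-transferable utilities. For $n$ goods and piecewise linear utilities described by $L$ bits, we prove that at most $L^{O(1)}\sub$ changes are forced along any increasing sequence of competitive equilibria. The same bound holds for the number of steps of the ascending auction that admits buyers one at a time. No polynomial bound is possible: every ascending auction that keeps priced goods over-demanded can be made to take $n^{\Omega(\log n)}$ steps, even with linear utilities.

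Our argument also shows that the parametric assignment problem with arbitrary real coefficients has at most $\sub$ breakpoints. Equivalently, every planar projection of the Birkhoff polytope has subexponentially many vertices. The best earlier bound known to us is $2^{O(n)}$, and whether the true answer is $2^{\Omega(n)}$ was open.
\end{abstract}

\section{Introduction}

When utility is transferable, prices and assignments can be studied separately, because every welfare maximizing assignment is supported by every equilibrium price vector. Income effects, taxes and disagreements about clickthrough rates destroy this separation. A buyer's ranking of two goods may then reverse as both become more expensive, and an auction that raises prices has to keep reassigning goods.

Alaei, Jain and Malekian \cite{AJM} identified this as the main obstacle to ascending auctions with non-transferable utilities. They gave an example with oscillating utility functions in which demand changes infinitely often, and they avoided auctions altogether by an inductive characterization of equilibria. Their example leaves open what happens for the utilities that bidders can actually report, such as linear or piecewise linear ones.

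This question is closely tied to an older one. In the \emph{parametric assignment problem}, the value of each buyer for each good is an affine function of one parameter, and one asks how many times the optimal assignment changes as the parameter sweeps the real line. A lower bound of $n^{\Omega(\log n)}$ has been known since 1983 \cite{C83}. Hrube\v{s} and Yehudayoff \cite{HY} gave an upper bound of $2^{O(n)}$ and posed the gap as an open problem.

In this paper we prove that both quantities are subexponential. Our results, for a market with $n$ goods and description length $L$, are as follows.
\begin{itemize}
\item Along any increasing sequence of competitive equilibria, at most $L^{O(1)}\sub$ changes of assignment are forced (Theorem~\ref{thm:main}). This holds although the market may have exponentially many equilibrium assignments.

\item The ascending auction that admits buyers one at a time reaches the lowest equilibrium in $L^{O(1)}\sub$ steps (Theorem~\ref{thm:auction}).

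\item Every ascending auction that keeps priced goods over-demanded takes $n^{\Omega(\log n)}$ steps on some market with linear utilities, whose slopes can be arbitrarily close to each other (Theorem~\ref{thm:lower}).

\item The parametric assignment problem has at most $\sub$ breakpoints, regardless of the size of its coefficients (Theorem~\ref{thm:param}).
\end{itemize}
The upper and lower bounds do not meet, and we do not determine which is closer to the truth.

The idea of the upper bounds is to give each moment of the auction a short name. A cycle of buyers and goods can make all its buyers indifferent at only one price level, unless it does so at every level. A short cycle therefore names a moment with few bits. The exchanges that actually take place may be along long cycles, so we zoom in on a given moment through nested time windows. Any $h$ consecutive windows supply $h$ independent cycles, and some combination of these is a cycle of length about $n/h$. The windows are chosen so that their contributions cannot cancel, and the short cycle then names one of them. Every moment is thus described by one short cycle and at most $h$ further choices of window, and we take $h$ near $\sqrt n$.

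\paragraph{Roadmap}
Section~\ref{sec:prelim} gives the model. Section~\ref{sec:auction} defines ascending auctions and proves the lower bound. Section~\ref{sec:main} contains the main theorem, and Section~\ref{sec:param} applies the method to parametric assignment. The remaining proofs are in the appendix.

\subsection{Related Work}

The model is that of Demange and Gale \cite{DG}, which extends the assignment game of Shapley and Shubik \cite{SS}. Existence of equilibria is due to Quinzii \cite{Q} and Gale \cite{G}. Demange, Gale and Sotomayor \cite{DGS} gave an ascending auction for quasilinear utilities, and Alkan and Gale \cite{AG} treated piecewise linear ones.

The usual measure of progress for piecewise linear utilities is the product of the slopes on the current assignment, and we use it too. It gives polynomial bounds when it takes few values, as in the rent division algorithms of Arunachaleswaran, Barman and Rathi \cite{ABR} and Velez \cite{V}. In general it takes exponentially many values. D\"utting, Henzinger and Weber \cite{DHW} describe a Hungarian-type mechanism for piecewise linear utilities and report a polynomial running time. Our results concern the path of prices, not the cost of computing its endpoint. By Theorem~\ref{thm:lower}, a polynomial procedure cannot both follow an ascending auction in our sense and stop at every change of demand.

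For parametric shortest paths the number of breakpoints is $n^{\Theta(\log n)}$. The upper bound is due to Gusfield \cite{Gu} and the lower bound to Carstensen \cite{C83}; see also Mulmuley and Shah \cite{MS}. Gusfield's proof splits a path at its midpoint, and no such argument is known for assignments. For flows with exponentially large capacities the number of breakpoints is exponential \cite{C83b}. Hrube\v{s} and Yehudayoff \cite{HY} study the assignment case as the shadow complexity of the Birkhoff polytope, in connection with lower bounds for arithmetic circuits.

We borrow several tools. That a union of nearly optimal matchings contains only nearly balanced cycles is a proximity argument in the style of Tardos \cite{T} and of Fenner, Gurjar and Thierauf \cite{FGT}. The short cycle bound in Lemma~\ref{lem:girth} goes back to Erd\H{o}s and P\'osa; see \cite{BS}. Section~\ref{sec:param} uses a counting argument of Goemans, reported in \cite{R}, and the appendix uses Gusfield's doubling argument. The new ingredient is the counting scheme of Theorem~\ref{thm:count}.

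\section{Preliminaries}\label{sec:prelim}

\paragraph{Model}
A market $M=(I,J,u)$ has a set $I$ of unit demand buyers and a set $J$ of $n\ge2$ goods. Buyer $i$ gets utility $u_i^j(x)$ from good $j$ at price $x\ge 0$, and utility $0$ if unmatched. Each $u_i^j$ is continuous, strictly decreasing and piecewise linear. Its pieces are listed with rational endpoints, slopes and intercepts, and $L\ge |I||J|$ is the total bit length of the market. We write $M_{-i}$ for the market without buyer $i$. Logarithms are binary unless written $\ln$.

\begin{definition}[Demand]
At a price vector $p\ge0$, the induced utility of buyer $i$ is $u_i(p)=\max(0,\max_j u_i^j(p^j))$. She \emph{demands} $j$ if $u_i^j(p^j)=u_i(p)$. The \emph{demand graph} joins each buyer to the goods she demands. We call $p$ \emph{tight} if every nonempty set $T$ of goods with positive prices is demanded by at least $|T|+1$ buyers.
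\end{definition}

\begin{definition}[Competitive Equilibrium (CE)]
A matching \emph{supports} $p$ if it lies in the demand graph and covers all goods with positive price and all buyers with positive induced utility. A price vector with a supporting matching is a CE.
\end{definition}

The CEs form a nonempty lattice with a lowest and a highest element \cite{DG}. We use the following facts, which hold for all continuous decreasing utilities that eventually become negative.

\begin{theorem}[Theorems 2, 4 and 5 of \cite{AJM}]\label{thm:known}\
\begin{enumerate}
\item[I.] The utility of buyer $i$ at the lowest CE of $M$ equals her induced utility at the highest CE of $M_{-i}$.
\item[II.] A CE is the lowest CE if and only if it is tight.
\item[III.] The lowest CE of $M$ is a CE of $M_{-i}$, for every buyer $i$.
\end{enumerate}
\end{theorem}

\section{Ascending Auctions with Non-Transferable Utilities}\label{sec:auction}

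An ascending auction should raise prices only while there is competition for the goods. We take this as the definition.

\begin{definition}[Ascending Auction]
An \emph{ascending auction} is a continuous nondecreasing path of tight price vectors from $0$ to a CE. Its number of \emph{steps} is the least number of time intervals, possibly single points, into which it can be divided so that the demand graph is constant on each.
\end{definition}

By Theorem~\ref{thm:known}.II the auction ends at the lowest CE. The standard example is the following version of the Hungarian method.

\begin{definition}[Entry Auction]
Buyers enter one at a time. Let $M$ be the market of the buyers present once $i$ has entered. Let $M(\theta)$ be obtained from $M$ by replacing each $u_i^j$ with $u_i^j-\theta$, and let $p(\theta)$ be its lowest CE. The phase of buyer $i$ follows $p(\theta)$ as $\theta$ falls from a large value to $0$.
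\end{definition}

\begin{lemma}\label{lem:entry}
The entry auction is an ascending auction. Let $\theta^*$ be the utility of $i$ at the lowest CE of $M$. Then $p(\theta)$ is constant for $0\le\theta\le\theta^*$. For $\theta\ge\theta^*$ it is the least CE $p$ of $M_{-i}$ with $u_i(p)\le\theta$.
\end{lemma}

With transferable utilities, one assignment supports every CE of $M_{-i}$, so no reassignment is needed inside a phase. Different slopes are enough to change this.

\begin{example}\label{ex}
There are two buyers and two goods, with $u_1^1(x)=u_1^2(x)=u_2^1(x)=10-x$ and $u_2^2(x)=12-2x$. Every vector $(x,x)$ with $0\le x<10$ is a CE. Buyer $2$ must get good $2$ when $x<2$ and good $1$ when $x>2$. All four pairs are in the demand graph only at prices $(2,2)$. Taking $n/2$ disjoint copies gives a market with $2^{n/2}$ equilibrium assignments.
\end{example}

The next theorem shows that such reassignments can be forced superpolynomially often.

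\begin{theorem}[Lower Bound]\label{thm:lower}
For every large $n$ there is a market with $n$ goods, $n+1$ buyers, linear utilities and $L=n^{O(1)}$, in which every ascending auction takes $n^{\Omega(\log n)}$ steps.
\end{theorem}

\begin{proof}
By \cite{C83,MS}, there is an acyclic network on $n$ vertices whose arc lengths are affine in $\lambda$, with integer coefficients of polynomial bit length, and whose shortest source--sink distance has $n^{\Omega(\log n)}$ linear pieces. Apply the standard reduction from shortest paths to assignment, giving missing pairs a very negative weight, and rescale $\lambda$. We obtain weights $v_e+\lambda b_e$ on the edges of $K_{n,n}$ and numbers $1<\lambda_0<\dots<\lambda_K<2$, with $K=n^{\Omega(\log n)}$, such that no perfect matching has maximum weight at two different $\lambda_k$.

All these numbers can be taken rational of polynomial bit length. So can a number $g>0$ such that, at each $\lambda_k$, every nonoptimal perfect matching is at least $g$ below the optimum. Let $V\ge1$ bound all $|v_e|$ and $|b_e|$, and choose $\varepsilon>0$ with $\varepsilon V<1/10$ and $20n\varepsilon V^2<g$.

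The market has $n$ regular buyers, with
\[
u_i^j(x)=3+\varepsilon v_{ij}-(1-\varepsilon b_{ij})x .
\]
One more buyer has utility $2-x$ for a fixed good $c$, and $-1-x$ for the other goods. At any CE some buyer is unmatched, which forces $p^c\ge2$. Hence an ascending auction passes, for every $k$, through a tight vector $p$ with $p^c=\lambda_k$.

Fix such a $p$. Every good with a positive price is demanded by a regular buyer, so all prices are at most $4$. On $[0,4]$ we have $|u_i^j(x)-(3-x)|\le5\varepsilon V$. A good demanded by a regular buyer therefore costs at most $10\varepsilon V$ more than any other good. Applying this to $c$ shows that all prices are positive. Applying it to every good then shows that all prices are within $10\varepsilon V$ of $\lambda_k$.

By tightness and Hall's theorem, the demand graph contains a perfect matching of the regular buyers. Any such matching maximizes, over all perfect matchings $\mu$,
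\[
\sum_{(i,j)\in\mu}u_i^j(p^j)=3n-\sum_jp^j+\varepsilon\sum_{(i,j)\in\mu}(v_{ij}+b_{ij}p^j).
\]
The last sum is within $10n\varepsilon V^2<g/2$ of the weight of $\mu$ at $\lambda_k$. So any such matching is optimal at $\lambda_k$, and the $K+1$ demand graphs are all different.
\end{proof}

\section{Chains of Competitive Equilibria}\label{sec:main}

This section proves the upper bounds for markets with non-transferable utilities.

\begin{definition}[Chain]
A \emph{chain} of length $K$ is a sequence of CEs $p_0\le p_1\le\dots\le p_K$ such that no matching supports two consecutive members.
\end{definition}

\begin{theorem}[Length of Chains]\label{thm:main}
Every chain has length at most $L^{O(1)}\sub$.
\end{theorem}

\begin{theorem}[Length of the Auction]\label{thm:auction}
The entry auction takes at most $L^{O(1)}\sub$ steps.
\end{theorem}

Theorem~\ref{thm:auction} is derived from Theorem~\ref{thm:main} in the appendix. The core of Theorem~\ref{thm:main} is a statement about matchings alone, which we prove first.

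\paragraph{Windows and pins}
Take a bipartite graph on $N\ge4$ vertices with real edge weights $b$, and perfect matchings $\mu_0,\dots,\mu_K$ with $b(\mu_0)<\dots<b(\mu_K)$. A \emph{move} is a pair $(t-1,t)$. A \emph{window} $R=[k,l]$, with $k<l$, consists of the moves between $k$ and $l$. Windows are \emph{disjoint} if they share no move. Put
\[
\Delta(R)=b(\mu_l)-b(\mu_k),\qquad
H(R)=\{e: e\text{ lies in some but not all of }\mu_k,\dots,\mu_l\}.
\]
For a cycle $Z$, let $b(Z)$ be the alternating sum of the weights along $Z$. It is defined up to sign. We say that $Z$ \emph{pins} $R$ if
\[
Z\subseteq H(R)\qquad\text{and}\qquad |b(Z)|\ge \Delta(R)/(2N).
\]

\begin{theorem}[Counting]\label{thm:count}
Let $B\ge1$, and suppose that
\begin{enumerate}
\item[(a)] $|b(Z)|\le 2N\Delta(R)$ for every window $R$ and every cycle $Z\subseteq H(R)$;
\item[(b)] no cycle pins more than $B$ pairwise disjoint windows.
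\end{enumerate}
Then $K\le B\cdot 2^{O(\sqrt N\log^{3/2}N)}$.
\end{theorem}

The proof uses the following classical fact, which is reproved in the appendix.

\begin{lemma}\label{lem:girth}
A graph on $N$ vertices formed by adding $h$ edges to a forest with the same connected components, where $1\le h\le N$, has a cycle of length at most $(4N/h)(2\log h+4)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $P=8N^2$. We build a tree of windows with root $[0,K]$. Given a node $R=[k,l]$, divide the interval $[b(\mu_k),b(\mu_l)]$ into $P$ closed parts of equal length. For each part, the moves whose two values both lie in that part form a child of $R$, if there are any. Thus $R$ has at most $P$ children, and each child $R'$ has $\Delta(R')\le\Delta(R)/P$.

A move of $R$ that belongs to no child has a division point strictly between its two values, so there are fewer than $P$ such moves. The tree is finite, and every move has a deepest node that contains it. Hence $K$ is at most $P$ times the number of nodes.

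Let $h=\lceil\sqrt{N\log N}\rceil$ and $\ell=(4N/h)(2\log h+4)=O(\sqrt{N\log N})$.

\medskip\noindent
\emph{Claim. Among any $h$ consecutive nodes $R_1\supseteq\dots\supseteq R_h$ of a downward path, one is pinned by a cycle of length at most $\ell$.}

\medskip
Write $H_t=H(R_t)$ and $\Delta_t=\Delta(R_t)$. We have $H_1\supseteq\dots\supseteq H_h$. Take a spanning forest of $H_h$ and extend it successively to $H_{h-1},\dots,H_1$. In the resulting forest $F$, the fundamental cycle of any edge of $H_t\setminus F$ lies in $H_t$.

Let $R_t=[k,l]$. The difference of the indicator vectors of $\mu_l$ and $\mu_k$ sums to zero at every vertex and is supported on at most $N$ edges of $H_t$. It is therefore a signed sum of at most $N$ fundamental cycles in $H_t$, each taken with alternating signs. Its weight is $\Delta_t$. So some edge $e_t\in H_t\setminus F$ has a fundamental cycle $Z_t$ with
\begin{equation}\label{eq:scale}
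\Delta_t/N\le |b(Z_t)|\le 2N\Delta_t,
\end{equation}
where the upper bound is (a). Since $2N\Delta_{t+1}\le\Delta_t/(4N)$, the ranges in \eqref{eq:scale} are disjoint. Hence the edges $e_1,\dots,e_h$ are distinct.

By Lemma~\ref{lem:girth}, the graph $F\cup\{e_1,\dots,e_h\}$ has a cycle $Z$ of length at most $\ell$. This cycle is a signed sum of those $Z_t$ with $e_t\in Z$. Let $t$ be the least such index. Then $Z\subseteq H_t$, and
\[
|b(Z)|\ \ge\ \frac{\Delta_t}{N}-\sum_{t'>t}2N\Delta_{t'}
\ \ge\ \frac{\Delta_t}{N}-\frac{4N\Delta_t}{P}\ =\ \frac{\Delta_t}{2N}.
\]
So $Z$ pins $R_t$, which proves the claim.

\medskip
A cycle $Z$ cannot pin both a node $R$ and a proper descendant $R'$. Otherwise (a) would give
\[
\Delta(R)/(2N)\le|b(Z)|\le2N\Delta(R')\le\Delta(R)/(4N).
\]
The nodes pinned by $Z$ are thus pairwise disjoint, and by (b) there are at most $B$ of them. There are at most $N^{\ell+1}$ cycles of length at most $\ell$. By the claim, every node is fewer than $h$ generations below either the root or a node pinned by such a cycle. Therefore
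\[
K\le P\,(1+BN^{\ell+1})\,P^h=B\cdot2^{O(\sqrt N\log^{3/2}N)}.\qedhere
\]
\end{proof}

It remains to verify (a) and (b) for a chain of equilibria. There is no welfare function to work with, so we use the price movements themselves to put the agents' utilities on a common scale.

\paragraph{Linear markets}
Suppose that $u_i^j(x)=v_e-a_ex$ with $a_e>0$ for every pair $e=(i,j)$. Define the weight and the \emph{slack} of $e$ by
\[
b_e=-\ln a_e,\qquad s_e(p)=u_i(p)+a_ep^j-v_e\ \ge 0 .
\]
The demand graph consists of the edges with zero slack.

Consider a path $j,i,j'$ through a buyer $i$. If $j$ costs $x$, then $i$ is indifferent between the two goods when $j'$ costs
\[
f(x)=\frac{v_{ij'}-v_{ij}+a_{ij}x}{a_{ij'}}.
\]
This map is affine and increasing, and $f(p^j)-p^{j'}=(s_{ij}(p)-s_{ij'}(p))/a_{ij'}$.

Compose these maps around a cycle $Z$, starting from a good $c$. The result is an affine map $\varphi$ of slope $e^{\pm b(Z)}$, and
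\begin{equation}\label{eq:phi}
\varphi(p^c)-p^c=\sum_{e\text{ from a good to a buyer}}\alpha_es_e(p)\ -\sum_{e\text{ from a buyer to a good}}\alpha_es_e(p)
\end{equation}
for some constants $\alpha_e>0$. If $b(Z)\neq0$, then $\varphi$ has a unique fixed point $\tau(Z,c)$. It is the price of $c$ in the unique solution of the equations $u_i+a_ep^j=v_e$ for $e=(i,j)\in Z$. In Example~\ref{ex} this price is $2$.

Given CEs $p\le p'$, say that a good \emph{shifts} if its price strictly rises, and that a buyer shifts if her induced utility strictly falls. The first half of the next proof is the usual decomposition argument \cite{DG,AJM}.

\begin{lemma}\label{lem:closest}
Let $p\le p'$ be CEs, and let $\mu$ support $p$. Among the matchings that support $p'$, let $\mu'$ minimize $|\mu\sd\mu'|$. Then $\mu\sd\mu'$ is a disjoint union of cycles, and all their vertices shift. None of these cycles lies in the demand graph of $p'$.
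\end{lemma}

\begin{proof}
A shifting buyer has positive utility at $p$. She is therefore matched by $\mu$, and her good must shift. A shifting good has positive price at $p'$. It is therefore matched by $\mu'$, and its buyer must shift. By counting, both $\mu$ and $\mu'$ match the shifting vertices perfectly among themselves.

The other vertices have the same prices and utilities in both equilibria. We may use $\mu$ on them and still support $p'$, so by minimality $\mu'$ agrees with $\mu$ there. Finally, if a cycle of $\mu\sd\mu'$ lay in the demand graph of $p'$, switching $\mu'$ along it would contradict minimality.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]\

\emph{Step 1: reduction to a linear market.} Regard the pieces of each $u_i^j$ as half-open intervals. Prices only rise, so the chain splits into at most $L+1$ runs, in each of which every $u_i^j$ is evaluated on a single piece. It suffices to bound one run. We may therefore assume that the market is linear, with coefficients taken from the input.

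Let $\mathcal T$ be the set of all numbers $\tau(Z,c)$. Each solves a nonsingular linear system with input coefficients. Hence there is a $\Lambda=L^{O(1)}$ with three properties:
\begin{itemize}
\item $|b_e|\le\Lambda$ for every $e$;
\item all equilibrium prices and all elements of $\mathcal T$ have absolute value at most $2^\Lambda$;
\item distinct elements of $\mathcal T$ differ by at least $2^{-\Lambda}$.
\end{itemize}

\emph{Step 2: the matchings.} Let $\mu_0$ support $p_0$, and obtain each $\mu_t$ from $\mu_{t-1}$ as in Lemma~\ref{lem:closest}. By the definition of a chain, $\mu_t\ne\mu_{t-1}$. All these matchings cover the same $N\le2n$ vertices, and we discard the other vertices. We may assume $K\ge1$, so $N\ge4$.

Write $s_e(t)$ for $s_e(p_t)$. For $k<l$ put
\[
\delta_j(k,l)=p_l^j-p_k^j,\qquad \delta_i(k,l)=u_i(p_k)-u_i(p_l).
\]
These numbers are nonnegative, and they are positive at every vertex that changes partner between $k$ and $l$. For $e=(i,j)\in H([k,l])$ we may thus define
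\[
\rho_e(k,l)=\ln\frac{a_e\,\delta_j(k,l)}{\delta_i(k,l)}.
\]
Since $s_e(l)-s_e(k)=a_e\delta_j(k,l)-\delta_i(k,l)$, we have
\begin{equation}\label{eq:rho}
s_e(l)-s_e(k)=\delta_i(k,l)\big(e^{\rho_e(k,l)}-1\big).
\end{equation}
Hence $\rho_e(k,l)\ge0$ on $\mu_k\setminus\mu_l$, and $\rho_e(k,l)\le0$ on $\mu_l\setminus\mu_k$.

In the alternating sum of $\rho_e$ around a cycle $Z$ the $\delta$'s cancel, leaving $\pm b(Z)$. Summing over the cycles of $\mu_k\sd\mu_l$ gives
\begin{equation}\label{eq:sum}
b(\mu_l)-b(\mu_k)=\sum_{e\in\mu_k\sd\mu_l}|\rho_e(k,l)| .
\end{equation}

Every cycle $Z$ of $\mu_{t-1}\sd\mu_t$ has $b(Z)\ne0$. Otherwise all its $\rho_e(t-1,t)$ would vanish, and by \eqref{eq:rho} it would lie in the demand graph of $p_t$, contrary to Lemma~\ref{lem:closest}. In particular $b(\mu_t)$ is strictly increasing in $t$.

For such a cycle and a good $c$ on it, \eqref{eq:phi} shows that $\varphi(x)-x$ is weakly of opposite signs at $x=p^c_{t-1}$ and $x=p^c_t$. So $\tau(Z,c)$ lies between these two prices. We record the consequence:
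\begin{equation}\label{eq:contains}
\text{if $c$ is a good of $H([k,l])$, then $p_k^c<p_l^c$ and $[p_k^c,p_l^c]$ meets $\mathcal T$.}
\end{equation}

The values $b(\mu_t)$ range over an interval of length at most $N\Lambda$. Cut it into $O(N^2\Lambda)$ parts of length at most $1/(4N)$. At most $O(N^2\Lambda)$ moves straddle a cut, so it suffices to bound the moves inside one part. From now on every window has $\Delta(R)\le1/(4N)$.

\emph{Step 3: condition (a).} Fix a window $R=[k,l]$. Abbreviate $\Delta=\Delta(R)$, $\delta=\delta(k,l)$ and $\rho=\rho(k,l)$. Let $e=(i,j)\in H(R)$, say $e\in\mu_t$ with $k\le t\le l$.

If $e\in\mu_k$, then $s_e(k)=0$. Otherwise $e\in\mu_t\setminus\mu_k$, and \eqref{eq:sum} gives $-\Delta\le\rho_e(k,t)\le0$. Then \eqref{eq:rho} and $s_e(t)=0$ give $s_e(k)\le\Delta\,\delta_i(k,t)$. Arguing in the same way between $t$ and $l$, we obtain in all cases
\begin{equation}\label{eq:slack}
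0\le s_e(k)\le\Delta\,\delta_i,\qquad 0\le s_e(l)\le(e^\Delta-1)\,\delta_i .
\end{equation}
By \eqref{eq:rho} it follows that $1-\Delta\le e^{\rho_e}\le e^\Delta$, so $|\rho_e|\le2\Delta$. Taking the alternating sum around a cycle $Z\subseteq H(R)$ gives $|b(Z)|\le2N\Delta$.

\emph{Step 4: condition (b).} Suppose that $Z$ pins $R=[k,l]$, and fix a good $c$ on $Z$. Let $(\bar u,\bar p)$ solve $\bar u_i+a_e\bar p^j=v_e$ on $Z$, so that $\bar p^c=\tau:=\tau(Z,c)$. For the goods and buyers of $Z$ put
\[
\eta_j=(p_k^j-\bar p^j)/\delta_j,\qquad \eta_i=(\bar u_i-u_i(p_k))/\delta_i .
\]
By \eqref{eq:slack}, each edge $e=(i,j)$ of $Z$ satisfies
\[
e^{\rho_e}\eta_j-\eta_i=s_e(k)/\delta_i\in[0,\Delta].
\]
Every signed partial sum of the $\rho_e$ along $Z$ has absolute value at most $2N\Delta\le1/2$. Chaining these equations around $Z$ therefore gives
\[
\eta_c=e^{\pm b(Z)}\eta_c+E,\qquad |E|\le2N\Delta .
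\]
Since $|b(Z)|\le1/2$, we have $|1-e^{\pm b(Z)}|\ge|b(Z)|/2\ge\Delta/(4N)$. Hence $|\eta_c|\le8N^2$, that is,
\begin{equation}\label{eq:pin}
|p_k^c-\tau|\le8N^2\,(p_l^c-p_k^c).
\end{equation}

Now take pairwise disjoint windows pinned by $Z$, using the same good $c$ for all of them. Their price intervals $[p_k^c,p_l^c]$ are nondegenerate and have disjoint interiors, so at most two contain $\tau$. Consider those on one side of $\tau$. Let $D_1>D_2>\cdots$ be the distances from $\tau$ to their far endpoints.

By \eqref{eq:pin}, the $m$-th interval has length at least $D_m/(8N^2+1)$. Therefore
\[
D_{m+1}\le\Big(1-\frac1{8N^2+1}\Big)D_m .
\]
We have $D_1\le2^{\Lambda+1}$. By \eqref{eq:contains}, each interval contains an element of $\mathcal T$ other than $\tau$, so every $D_m\ge2^{-\Lambda}$. There are thus $O(N^2\Lambda)$ intervals, and (b) holds with $B=O(N^2\Lambda)$.

Theorem~\ref{thm:count} now bounds the number of moves in each part. Summing over the parts and the runs completes the proof.
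\end{proof}

\section{Application to Parametric Assignment}\label{sec:param}

Consider a search engine that assigns ads to slots. It scores each pair $e$ by $v_e+\lambda b_e$, where $v_e$ is the advertiser's value, $b_e$ measures quality for the user, and $\lambda$ sets the trade-off. The assignments that are optimal for some $\lambda$ trace the frontier between the two objectives. The next theorem bounds the number of corners of this frontier. Unlike Theorem~\ref{thm:main}, it does not depend on the size of the numbers.

\begin{theorem}[Parametric Assignment]\label{thm:param}
Take a bipartite graph with $n$ vertices on each side that has a perfect matching, and arbitrary real edge weights $v$ and $b$. The function
\[
\lambda\mapsto\max_{\mu\text{ perfect}}\big(v(\mu)+\lambda b(\mu)\big)
\]
has at most $\sub$ breakpoints.
\end{theorem}

Each vertex of a polygon lies on its upper or its lower boundary. Applying the theorem to $(v,b)$ and to $(-v,b)$ gives the following.

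\begin{corollary}
Every linear image in the plane of the polytope of $n\times n$ doubly stochastic matrices has at most $\sub$ vertices.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
Let $N=2n$ and $w_\lambda=v+\lambda b$. Choose $\lambda_0<\dots<\lambda_K$, one in the interior of each linear piece, and let $\mu_t$ be optimal at $\lambda_t$. The slopes $b(\mu_t)$ are strictly increasing. Choose an optimal dual solution at each $\lambda_t$, and let $s_e(t)\ge0$ be the dual slacks. Then every perfect matching $\mu$ satisfies
\[
\sum_{e\in\mu}s_e(t)=w_{\lambda_t}(\mu_t)-w_{\lambda_t}(\mu).
\]
We check the two conditions of Theorem~\ref{thm:count}.

\emph{Condition (a).} Fix $R=[k,l]$, and put $\Delta=\Delta(R)$ and $T=\lambda_l-\lambda_k$. For $k\le t\le l$, the optimality of $\mu_t$ at $\lambda_t$ gives
\[
\sum_{e\in\mu_t}s_e(k)\le(\lambda_t-\lambda_k)\big(b(\mu_t)-b(\mu_k)\big)\le T\Delta .
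\]
Likewise $\sum_{e\in\mu_t}s_e(l)\le T\Delta$. So every edge of $H(R)$ has both slacks in $[0,T\Delta]$. The dual variables cancel in an alternating sum around a cycle. Hence every cycle $Z\subseteq H(R)$ satisfies
\begin{equation}\label{eq:ends}
|v(Z)+\lambda b(Z)|\le NT\Delta/2\qquad\text{for }\lambda\in\{\lambda_k,\lambda_l\}.
\end{equation}
Subtracting the two values gives $|b(Z)|\le N\Delta$.

\emph{Condition (b).} Let $\beta=|b(Z)|>0$ and $\tau=-v(Z)/b(Z)$. If $Z$ pins $R$, then \eqref{eq:ends} gives $|\lambda_k-\tau|\le N^2T$. By (a) and the definition of a pin, we also have $\beta/(2N)\le\Delta(R)\le2N\beta$.

Take pairwise disjoint windows pinned by $Z$. At most two of their intervals $[\lambda_k,\lambda_l]$ contain $\tau$. Order those on one side of $\tau$ by the distances $D_1>D_2>\cdots$ from $\tau$ to their far endpoints. As before,
\[
D_{m+1}\le\Big(1-\frac1{N^2+1}\Big)D_m .
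\]

For the $m$-th window $[k,l]$, put $y_m=|w_\tau(\mu_l)-w_\tau(\mu_k)|$. The affine function $\lambda\mapsto w_\lambda(\mu_l)-w_\lambda(\mu_k)$ has slope $\Delta(R)$ and vanishes somewhere in $[\lambda_k,\lambda_l]$. Hence $0<y_m\le2N\beta D_m$, and $y_m\ge\beta D_{m+1}/(2N)$ unless $m$ is the last index. So there is a $g=O(N^2\log N)$ such that $y_{m+g}\le y_m/2$ whenever both are defined.

We finish with Goemans's argument \cite{R}. Suppose the sequence $y_1,y_{1+g},y_{1+2g},\dots$ has $r$ terms. Each term is positive and at most half the one before, so the $2^r$ subset sums are distinct. Each term is a combination, with coefficients in $\{-1,0,1\}$, of the at most $N^2$ numbers $w_\tau(e)$. Every subset sum is thus an integer combination of these numbers with coefficients in $[-r,r]$. It follows that $2^r\le(2r+1)^{N^2}$, so $r=O(N^2\log N)$.

Thus (b) holds with $B=O(N^4\log^2N)$, and Theorem~\ref{thm:count} applies.
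\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AJM} S.~Alaei, K.~Jain and A.~Malekian. Competitive equilibria in two sided matching markets with non-transferable utilities. arXiv:1006.4696.
\bibitem{AG} A.~Alkan and D.~Gale. The core of the matching game. \emph{Games and Economic Behavior} 2, 1990.
\bibitem{ABR} E.~R. Arunachaleswaran, S.~Barman and N.~Rathi. Fully polynomial-time approximation schemes for fair rent division. arXiv:1807.04163.
\bibitem{BS} B.~Bollob\'as and E.~Szemer\'edi. Girth of sparse graphs. \emph{Journal of Graph Theory} 39, 2002.
\bibitem{C83} P.~J. Carstensen. \emph{The complexity of some problems in parametric linear and combinatorial programming}. PhD thesis, University of Michigan, 1983.
\bibitem{C83b} P.~J. Carstensen. Complexity of some parametric integer and network programming problems. \emph{Mathematical Programming} 26, 1983.
\bibitem{DG} G.~Demange and D.~Gale. The strategy structure of two-sided matching markets. \emph{Econometrica} 53, 1985.
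\bibitem{DGS} G.~Demange, D.~Gale and M.~Sotomayor. Multi-item auctions. \emph{Journal of Political Economy} 94, 1986.
\bibitem{DHW} P.~D\"utting, M.~Henzinger and I.~Weber. An expressive mechanism for auctions on the web. \emph{ACM Transactions on Economics and Computation} 4, 2015.
\bibitem{FGT} S.~Fenner, R.~Gurjar and T.~Thierauf. Bipartite perfect matching is in quasi-NC. \emph{STOC}, 2016.
\bibitem{G} D.~Gale. Equilibrium in a discrete exchange economy with money. \emph{International Journal of Game Theory} 13, 1984.
\bibitem{Gu} D.~Gusfield. \emph{Sensitivity analysis for combinatorial optimization}. PhD thesis, University of California, Berkeley, 1980.
\bibitem{HY} P.~Hrube\v{s} and A.~Yehudayoff. Shadows of Newton polytopes. \emph{CCC}, 2021.
\bibitem{MS} K.~Mulmuley and P.~Shah. A lower bound for the shortest path problem. \emph{Journal of Computer and System Sciences} 63, 2001.
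\bibitem{Q} M.~Quinzii. Core and competitive equilibria with indivisibilities. \emph{International Journal of Game Theory} 13, 1984.
\bibitem{R} T.~Radzik. Newton's method for fractional combinatorial optimization. \emph{FOCS}, 1992.
\bibitem{SS} L.~S. Shapley and M.~Shubik. The assignment game I: the core. \emph{International Journal of Game Theory} 1, 1971.
\bibitem{T} \'E.~Tardos. A strongly polynomial minimum cost circulation algorithm. \emph{Combinatorica} 5, 1985.
\bibitem{V} R.~A. Velez. A polynomial algorithm for maxmin and minmax envy-free rent division on a soft budget. arXiv:2002.02966.
\end{thebibliography}

\appendix
\section{Other Results and Omitted Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:entry}]
For $0\le\theta\le\theta^*$, the lowest CE of $M$ is a tight CE of $M(\theta)$. By Theorem~\ref{thm:known}.II it equals $p(\theta)$.

Let $\theta\ge\theta^*$. Applying Theorem~\ref{thm:known}.I to $M$ and to $M(\theta)$ shows that $i$ has utility $0$ at the lowest CE of $M(\theta)$. Hence $u_i(p(\theta))\le\theta$, and by Theorem~\ref{thm:known}.III the vector $p(\theta)$ is a CE of $M_{-i}$. Conversely, every CE of $M_{-i}$ with $u_i(p)\le\theta$ is a CE of $M(\theta)$, with $i$ unmatched. So $p(\theta)$ is the least such vector. In particular it rises as $\theta$ falls, and for large $\theta$ it is the lowest CE of $M_{-i}$, where the previous phase ended.

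A good that $i$ demands in $M(\theta)$ is also demanded by her in $M$. So $p(\theta)$ is tight in $M$, and hence in the full market.

For continuity, let $\theta_m\to\theta$. Prices are bounded, so we may pass to a subsequence on which $p(\theta_m)$ converges, and on which the demand graph and a supporting matching are constant. The limit is a tight CE of $M(\theta)$, and therefore equals $p(\theta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:girth}]
The graph has at most $2N$ edges, and its cycle space has dimension $h$. Let $q=4N/h$. A \emph{thread} is a maximal path, possibly closed, whose internal vertices have degree $2$. Repeatedly delete vertices of degree at most $1$ and threads with more than $q$ edges.

Deleting a thread lowers the dimension by at most $1$, and fewer than $2N/q=h/2$ threads are deleted. So a nonempty graph remains. It has minimum degree at least $2$, and all its threads have at most $q$ edges.

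If some component is a cycle, we are done. Otherwise take a component and replace each thread by one edge. This gives a multigraph of minimum degree at least $3$ whose cycle space has dimension at most $h$, so it has at most $2h$ vertices. Breadth first search finds a cycle in it of length at most $2\lceil\log 2h\rceil\le2\log h+4$. Restoring the threads multiplies the length by at most $q$.
\end{proof}

\begin{lemma}\label{lem:convex}
In a linear market, let $p\le p'\le p''$ be CEs. A matching $\mu$ that supports $p$ and $p''$ also supports $p'$.
\end{lemma}

\begin{proof}
Obtain $\mu'$ from $\mu$ as in Lemma~\ref{lem:closest}, and suppose that $\mu\sd\mu'$ contains a cycle $Z$. Traverse $Z$ from a good $c$, starting with an edge of $\mu$. By \eqref{eq:phi}, $\varphi(x)-x\le0$ at $x=p^c$ and at $x=p''^c$. Since $\varphi$ is affine, the same holds at $x=p'^c$.

At $p'$ the edges of $\mu'$ have zero slack. So \eqref{eq:phi} forces the edges of $\mu$ on $Z$ to have zero slack at $p'$ as well. This contradicts Lemma~\ref{lem:closest}, and therefore $\mu'=\mu$.
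\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:auction}]
There are at most $L$ phases. Fix the phase of buyer $i$. By Lemma~\ref{lem:entry} we need only consider $\theta\ge\theta^*$, where the vectors $p(\theta)$ form a monotone family of CEs of $M_{-i}$. Divide this range into at most $L+1$ intervals on which every utility function is evaluated on a single piece. Fix one of them and treat the market as linear.

By Lemma~\ref{lem:convex}, the values of $\theta$ at which a given matching of $M_{-i}$ supports $p(\theta)$ form an interval. For a finite family of intervals covering a range, the size of a smallest subcover equals the largest number of points no two of which lie in a common member. Such points give a chain. By Theorem~\ref{thm:main}, the range is therefore covered by $L^{O(1)}\sub$ intervals, each with a fixed supporting matching $\mu$. It suffices to show that each of these contributes $L^{O(1)}n^{O(\log n)}$ steps.

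Fix $\mu$. It also supports $p=p(\theta)$ in $M(\theta)$, with $i$ unmatched. For each good $k$, let $g^k(\theta)$ be the largest of the following numbers:
\begin{itemize}
\item $0$;
\item $(v_{ik}-\theta)/a_{ik}$;
\item $v_{i'k}/a_{i'k}$, for each other unmatched buyer $i'$ of $M$.
\end{itemize}
For each matched good $j$ and each good $k$, let $f_{jk}$ be the increasing affine map of the path from $j$ through its buyer to $k$. Nonnegativity of prices and slacks gives
\[
p^k\ge g^k(\theta),\qquad p^k\ge f_{jk}(p^j).
\]

Let $T$ be the set of goods that cannot be reached from a good $j$ with $p^j=g^j(\theta)$ along arcs whose inequality holds with equality. The goods of $T$ have positive prices, and in $M(\theta)$ they are demanded only by the buyers matched to $T$. Since $p$ is tight in $M(\theta)$, the set $T$ is empty.

Let $F^{r}_{jk}$ be the maximum of the compositions of the maps $f$ along walks from $j$ to $k$ with at most $2^r$ arcs. The empty walk gives the identity, and the maximum is $-\infty$ if there is no walk. We have shown that
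\[
p^k(\theta)=\max_j F^{r}_{jk}\big(g^j(\theta)\big)\qquad\text{for }r=\lceil\log n\rceil .
\]
We now use Gusfield's doubling argument \cite{Gu}. Each finite $F^r_{jk}$ is increasing, convex and piecewise linear, and
\[
F^{r+1}_{jk}=\max_m F^r_{mk}\circ F^r_{jm}.
\]
For such functions, the number of pieces of a composition or of a maximum is at most the sum of the numbers of pieces. Hence $F^r_{jk}$ has at most $(2n)^r$ pieces. Each $g^j$ has at most two, so $p(\theta)$ has $n^{O(\log n)}$ affine pieces on our interval.

On one such piece, each buyer's utility for each good is affine in $\theta$. The demand graph can change only where two of these functions cross or one of them crosses zero. That happens $L^{O(1)}$ times, which completes the proof.
\end{proof}

\end{document}
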